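# Topological stability of boundary actions of nonuniform higher rank lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be an irreducible lattice in a semisimple Lie group G of real rank at least two, and let Q be a parabolic subgroup. We prove that every action of Γ by homeomorphisms of G/Q that is C⁰-close to the standard action is semi-conjugate to it. This applies to SLₙ(ℤ) acting on ℝPⁿ⁻¹ for n ≥ 3. It proves, in higher rank, a conjecture of Connell, Islam, Nguyen and Spatzier. More generally, we determine exactly which boundary actions of lattices have the shadowing property. The main tool is a Hartogs-type extension theorem for pseudo-orbits defined outside a horoball.

## 1. Introduction

Let Γ be a group with a finite symmetric generating set S. An action ρ₀ of Γ on a compact metric space $\mathcal F$ is *topologically stable* if the following holds for every δ > 0. For every $\rho\in\operatorname{Hom}(\Gamma,\operatorname{Homeo}(\mathcal F))$ sufficiently close to ρ₀, there is a continuous surjection $\phi:\mathcal F\to\mathcal F$, δ-close to the identity, with $\phi\circ\rho(\gamma)=\rho_0(\gamma)\circ\phi$ for all γ ∈ Γ.

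### Previous results

Sullivan [Su] proved that convex cocompact Kleinian groups are stable under C¹ perturbation. Topological stability of boundary actions was proved by Bowden and Mann [BM] for closed negatively curved manifolds. Mann and Manning [MM] and Mann, Manning and Weisman [MMW1] extended it to hyperbolic groups.

In the presence of cusps, Mann, Manning and Weisman [MMW2] proved a conditional theorem for relatively hyperbolic groups. It assumes that the perturbation is already semi-conjugate to the standard action on each cusp group. They show that such an assumption is needed for cusped hyperbolic surfaces and 3-manifolds.

For *uniform* lattices acting on G/Q, smooth local rigidity in higher rank is due to Kanai [Ka] and Katok and Spatzier [KS], and Lipschitz stability to Kapovich, Kim and Lee [KKL]. Connell, Islam, Nguyen and Spatzier [CINS] proved topological stability, and conjectured that their theorem extends to nonuniform lattices. In view of the examples just mentioned, this is primarily a question about higher rank.

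Kim [Ki] has since extended the uniform case to meandering-hyperbolic actions. Nguyen and Weisman [NW] treated uniform lattices of Euclidean buildings. They note that no C⁰ stability result, even a conditional one, was known for nonuniform lattices in higher rank. Brown, Rodriguez Hertz and Wang [BRW] do prove local rigidity for such lattices, but for actions by Cʳ diffeomorphisms with r above a threshold that is at least 1.

One obstacle is that these actions need not be expanding. At a rational point of ℝPⁿ⁻¹, every element of SLₙ(ℤ) has Jacobian at most 1.

### Results

Throughout, G is a connected semisimple Lie group with finite centre and no compact factors, Q is a parabolic subgroup, and $\mathcal F=G/Q$.

**Theorem A.** *If G has real rank at least 2 and Γ < G is an irreducible lattice, then the action of Γ on G/Q is topologically stable.*

No hypothesis is made on the perturbed cusp groups. Semi-conjugacy cannot be improved to conjugacy, because of the Denjoy-type examples in [CINS].

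We prove a stronger statement. An *ε-pseudo-orbit* is a family $(z_\gamma)_{\gamma\in\Gamma}$ in $\mathcal F$ with $d(sz_\gamma,z_{s\gamma})\le\varepsilon$ for all s ∈ S and γ ∈ Γ. It is *δ-shadowed* by ξ if $d(\gamma\xi,z_\gamma)\le\delta$ for all γ. The action has the *shadowing property* [OT] if for every δ > 0 there is ε > 0 such that every ε-pseudo-orbit is δ-shadowed. It is *expansive* if $\inf_{\xi\ne\eta}\sup_\gamma d(\gamma\xi,\gamma\eta)>0$.

For any lattice Γ < G there is a decomposition $\operatorname{Ad}G=\prod G_j$ such that Ad Γ contains, with finite index, a product of irreducible lattices $\Gamma_j<G_j$. Correspondingly $\mathcal F=\prod\mathcal F_j$. We say that the action *has a rank one cusp* if, for some j, the group $G_j$ has real rank one, $\Gamma_j$ is nonuniform, and $\mathcal F_j$ is not a point.

**Theorem B.** *Let Γ < G be any lattice. Its action on G/Q has the shadowing property if and only if it has no rank one cusp. In that case the action is expansive and topologically stable.*

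Theorem B contains Theorem A. It also lets us extend the structural stability theorem of [KKL] to nonuniform lattices.

**Theorem C.** *Suppose there is no rank one cusp. For every L ≥ 1 there are a finite set E ⊂ Γ and a C⁰-neighbourhood $\mathcal U$ of ρ₀ with the following property. If $\rho\in\mathcal U$ and $\rho_0(\gamma)\rho(\gamma)^{-1}$ is L-Lipschitz for every γ ∈ E, then ρ is topologically conjugate to ρ₀. In particular, this holds for all C¹-small perturbations.*

In real hyperbolic geometry stability fails in every dimension, including dimensions n ≥ 4, where the lattices are locally rigid in SO(n,1) [GR].

**Proposition D.** *If $\Gamma\backslash\mathbb H^n$, n ≥ 3, is a finite volume manifold with a torus cusp, then the action of Γ on $\partial\mathbb H^n$ is not topologically stable.*

### Method

A pseudo-orbit defines a slowly varying map from the thick part of the symmetric space X to $\mathcal F$. This is a discrete version of the perturbed leaves used in [BM, CINS]. Theorem 2.2 says that in higher rank, such a map defined outside a horoball is close to a constant, and so extends across the horoball.

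By reduction theory, the boundary of a very large thick part looks locally like a horosphere. We can therefore extend the map into the cusps one unit at a time, as one extends holomorphic functions across pseudoconcave boundaries. Expansiveness prevents the errors from accumulating.

## 2. Fields on horoball complements

Until §7.2 we assume that G has trivial centre and Q ≠ G.

Fix an Iwasawa decomposition G = NAK, and let X = G/K with base point o. Using the Killing form, we regard the restricted roots as vectors in $\mathfrak a=\operatorname{Lie}A$. We normalise the metric on X so that $t\mapsto e^{tY}o$ has speed |Y|. A *flat* is a set gAo.

Let $\mathfrak a^+$ be the closed positive chamber and W the Weyl group, with representatives $\dot w\in K$. Fix $H\in\mathfrak a$ with α(H) ≥ 1 for all positive roots α. Let P = MAN and P⁻ = MAN⁻ be the opposite minimal parabolic subgroups. The big cell $\mathcal O=PN^-=NP^-$ is Zariski open in G.

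We may assume that Q is the stabiliser of the endpoint of a ray $e^{t\xi_+}o$ with $\xi_+\in\mathfrak a^+$. We identify the A-fixed points of $\mathcal F$ with the vectors $\xi\in W\xi_+$. The map
$$V\mapsto e^V\xi,\qquad V\in\bigoplus_{\alpha(\xi)<0}\mathfrak g_\alpha,$$
is an A-equivariant chart at ξ. The space $\mathcal F$ is the disjoint union of the Schubert cells Nξ, whose closures are described by the Bruhat order.

Let d be a K-invariant Riemannian distance on $\mathcal F$. For x = go put
$$d_x(\xi,\eta)=d(g^{-1}\xi,g^{-1}\eta).$$
There is κ ≥ 1 with $d_x\le\kappa d_y$ whenever d(x,y) ≤ 1.

Let δ₀ be the least distance between distinct A-fixed points. By the Bruhat decomposition, any two flags, of the same or of different types, can be moved simultaneously to A-fixed flags. Hence:

$$\text{if }\xi\ne\eta,\text{ then }d_x(\xi,\eta)\ge\delta_0\text{ for all }x\text{ in some flat.}\tag{2.1}$$

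For $\tau\in\mathfrak a^+$ define
$$b_\tau(ue^Yo)=-\langle\tau,Y\rangle\quad(u\in N,\ Y\in\mathfrak a),\qquad \Omega_\tau=\{b_\tau\ge0\}.$$
If |τ| = 1, then $b_\tau$ is a Busemann function, so it is convex and 1-Lipschitz, and $\Omega_\tau$ is the complement of a horoball.

Call a unit vector $\tau\in\mathfrak a^+$ *admissible* if it has nonzero component in every simple factor of $\mathfrak g$. In that case $\langle\tau,Y\rangle>0$ for all nonzero $Y\in\mathfrak a^+$, because the fundamental weights of an irreducible root system have positive inner products.

**Lemma 2.1.** *(a) For g in a compact subset of $\mathcal O$, the quantity $|b_\tau(ge^Yo)+\langle\tau,Y\rangle|$ is bounded uniformly over $Y\in-\mathfrak a^+$ and unit vectors $\tau\in\mathfrak a^+$.*

*(b) For each unit vector $\tau\in\mathfrak a^+$, the function $b_\tau$ is unbounded above on every flat.*

*Proof.* For (a), write $g=p\bar u$ with p ∈ P and $\bar u\in N^-$. Then $ge^Y=pe^Y(e^{-Y}\bar ue^Y)$, and the last factor is bounded. For (b), the Bruhat decomposition gives, for each g, some w with $g\dot w\in\mathcal O$. Apply (a). ∎

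An *ε-field* on Ω ⊂ X is a map $\sigma:\Omega\to\mathcal F$, not necessarily continuous, such that
$$d_x(\sigma(x),\sigma(y))\le\varepsilon\quad\text{whenever }x,y\in\Omega\text{ and }d(x,y)\le1.$$
A point ξ *δ-shadows* σ on a subset of Ω if $d_x(\sigma(x),\xi)\le\delta$ for all x in that subset. These notions are invariant under G, which acts on fields by $(g\sigma)(x)=g\sigma(g^{-1}x)$.

**Theorem 2.2.** *Suppose G has rank at least 2. Let Θ be a compact set of admissible vectors. For every δ > 0 there is ε > 0 such that, for each τ ∈ Θ, every ε-field on $\Omega_\tau$ is δ-shadowed on $\Omega_\tau$.*

**Corollary 2.3.** *In any rank, for every δ > 0 there is ε > 0 such that every ε-field on X is δ-shadowed on X.*

*Proof.* In rank at least 2, apply the theorem to the sets $e^{t\tau}\Omega_\tau$, which exhaust X, and take a limit of the shadowing points. In rank one, first pull the field back to X × X, regarding $\mathcal F$ as (G × G)/(Q × G). ∎

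Sections 3–5 prove Theorem 2.2.

## 3. Sequences of fields

Let $\tau_n\to\tau$, with all these vectors admissible. Let $\sigma_n$ be an $\varepsilon_n$-field on $\Omega_n=\Omega_{\tau_n}$, where $\varepsilon_n\to0$. It suffices to find, along a subsequence, points $\xi_n$ such that
$$\sup_{x\in\Omega_n}d_x(\sigma_n(x),\xi_n)\to0.\tag{3.1}$$

We write $\eta_n\approx\eta_n'$ if $d(\eta_n,\eta'_n)\to0$. Our statements about sequences apply equally to subsequences. Thus a statement proved for every sequence of parameters holds uniformly in those parameters.

Put
$$\mathfrak h_n=\{Y\in\mathfrak a:\langle\tau_n,Y\rangle\le0\},\qquad B_n=N\exp\mathfrak h_n.$$
Then $B_n$ is a semigroup and $\Omega_n=B_no$. For $go\in\Omega_n$ define
$$f_n(g)=g^{-1}\sigma_n(go).$$

Two points of $\Omega_n$ at bounded distance are joined in $\Omega_n$ by a path of bounded length: follow a one-parameter subgroup of N and then one of A. Consequently
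$$f_n(g_nh_n)\approx h_n^{-1}f_n(g_n)\tag{3.2}$$
whenever $h_n$ is bounded in G and both sides are defined.

Let $\mathcal A\subset\Lambda\subset\mathcal F$ be closed A-invariant sets, and let $Y\in\mathfrak a$. Call $\mathcal A$ a *Y-attractor in Λ* if there is r > 0 such that every η ∈ Λ with $d(e^{-jY}\eta,\mathcal A)\le r$ for all integers j ≥ 1 lies in $\mathcal A$. The charts above give two examples with $\Lambda=\mathcal F$:

* each $\xi\in W\xi_+$ is a ξ-attractor;
* $\xi_+$ is a Y-attractor for every Y in the interior of $\mathfrak a^+$.

**Lemma 3.1.** *Let $\mathcal A$ be a Y-attractor in Λ, and let $Y_n\to Y$. Suppose that $\eta_n(t)=f_n(g_ne^{-tY_n})$ is defined for $0\le t\le T_n$, that $\sup_t d(\eta_n(t),\Lambda)\to0$, and that $d(\eta_n(0),\mathcal A)\to0$. Then $\sup_t d(\eta_n(t),\mathcal A)\to0$.*

*Proof.* By (3.2), $\eta_n(t+t')\approx e^{t'Y}\eta_n(t)$ for bounded t′, so it suffices to consider integer times. If the conclusion fails, there are r′ ∈ (0,r] and, along a subsequence, a first integer $j_n$ with $d(\eta_n(j_n),\mathcal A)>r'$. Invariance of $\mathcal A$ forces $j_n\to\infty$.

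Pass to a limit η of $\eta_n(j_n)$. Then $\eta\in\Lambda\setminus\mathcal A$. But $e^{-jY}\eta=\lim\eta_n(j_n-j)$ is within r of $\mathcal A$ for every j ≥ 1, a contradiction. ∎

## 4. Finding the shadowing point

In this section we find $\xi_n$ and prove (3.1) on a certain union of half-flats.

**Proposition 4.1.** *Along a subsequence, there are $\xi\in W\xi_+$ and $\xi_n\in N\xi$ such that*
$$f_n(p_n)\approx\xi\quad\text{whenever }p_n\in B_n\text{ and }p_n\xi=\xi_n.\tag{4.1}$$

Pass to a subsequence along which the closures of $f_n(B_n)$ converge in the Hausdorff metric to a set Λ. By (3.2), Λ is N-invariant, so it is a union of Schubert cells. Choose a cell Nξ ⊂ Λ of maximal dimension, with $\xi\in W\xi_+$. This cell is open in Λ. Put
$$I=\{\alpha>0:\alpha(\xi)<0\},\qquad J=\{\beta>0:\beta(\xi)\ge0\}.$$
Let $N_I,N_J\subset N$ be the corresponding subgroups, with Lie algebras $\mathfrak n_I,\mathfrak n_J$. The group $N_J$ is the stabiliser of ξ in N, and $N_I$ acts simply transitively on Nξ. We use a Euclidean norm on $\mathfrak g$ for which the root spaces are orthogonal.

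If I is empty, then Λ = {ξ} and the proposition is immediate. So assume I ≠ ∅. Choose r > 0 with $\Lambda\cap\bar B(\xi,r)\subset N\xi$. The forward $e^H$-orbit of any point of Nξ other than ξ leaves every compact subset of Nξ. Hence ξ is a (−H)-attractor in Λ, with this value of r. Define
$$\mathcal S_n=\{g\in N:\ d(f_n(ge^Y),\xi)\le r\text{ for all }Y\in\mathfrak h_n\}.$$
We will show that for large n this set is nonempty and right $N_J$-invariant.

### 4.1. Correcting by elements of $N_I$

**Lemma 4.2.**

*(a) $f_n\to\xi$ uniformly on $\mathcal S_n\exp\mathfrak h_n$, and $\mathcal S_n$ is closed for large n.*

*(b) If $p_n\in B_n$ and $f_n(p_n)\approx\xi$, there are $v_n\to1$ in $N_I$ with $p_nv_n\in\mathcal S_n\exp\mathfrak h_n$ for large n. In particular $\mathcal S_n\neq\emptyset$ for large n.*

*(c) For large n the following holds. Let $g\in\mathcal S_n$, $Y\in\mathfrak h_n$ and $Z\in\mathfrak n_J$, with $|\operatorname{Ad}(e^{-Y})Z|\le1$. Then there is $V\in\mathfrak n_I$ with $|\operatorname{Ad}(e^{-Y})V|\le1$ and $ge^Ze^V\in\mathcal S_n$.*

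*Proof.* (a) Let η be a limit of values of $f_n$ on $\mathcal S_n\exp\mathfrak h_n$. These sets are stable under right multiplication by $e^{-H}$. So $e^{jH}\eta\in\Lambda\cap\bar B(\xi,r)$ for all j ≥ 0, which gives η = ξ.

If $g\in\overline{\mathcal S_n}$ and $Y\in\mathfrak h_n$, then $ge^Y=g'e^Yu$ with $g'\in\mathcal S_n$ and u arbitrarily close to 1. By (3.2) and the first assertion, $g\in\mathcal S_n$ once n is large.

(b) Give $N_I$ the left invariant metric defined by our norm, and let |v| be the distance from v to 1. Put $a=e^{-H}$, so that $|ava^{-1}|\le|v|/2$.

The set $\Lambda\cap\bar B(\xi,r)$ is a compact subset of $N_I\xi$. By the definition of Λ and (3.2), there are $r_n\to0$ with the following property. If $p\in B_n$ and $d(f_n(p),\xi)\le r/2$, then some $v\in N_I$ satisfies
$$d(f_n(p),v\xi)\le r_n,\qquad d(f_n(pv),\xi)\le r_n.$$
We may assume also that $d(f_n(p_n),\xi)\le r_n$.

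Fix a large n and put $c_0=p_n$. Suppose that $d(f_n(c_{j-1}),\xi)\le r_n$. By (3.2), $d(f_n(c_{j-1}a),\xi)$ is bounded by a quantity that is independent of j and tends to zero with n. We can therefore choose $y_j\in N_I$ so that $c_j=c_{j-1}ay_j$ satisfies $d(f_n(c_j),\xi)\le r_n$. Moreover $\sup_j|y_j|\to0$ as n → ∞.

The products
$$u_j=(ay_{j+1}a^{-1})(a^2y_{j+2}a^{-2})\cdots$$
converge, and $|u_j|\le\sup_l|y_l|$. Since $c_ju_ja=c_{j+1}u_{j+1}$, we have $p_nu_0a^j=c_ju_j$. Put $v_n=u_0$ and write $p_nv_n=g_ne^{Y_n}$ with $g_n\in N$. We have shown that
$$\sup_{j\ge0}d\big(f_n(g_ne^{Y_n-jH}),\xi\big)\to0.$$

Now let $Y_n'\in\mathfrak h_n$ be arbitrary. Choose $j_n$ so large that $(Y_n'-Y_n)/j_n\to0$. The segment from $Y_n-j_nH$ to $Y'_n$ lies in $\mathfrak h_n$. Traversed in time $j_n$, it has velocity tending to H. Lemma 3.1, applied to the (−H)-attractor ξ in Λ, gives $f_n(g_ne^{Y_n'})\approx\xi$. Thus $g_n\in\mathcal S_n$ for large n. The last assertion follows because ξ ∈ Λ.

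(c) We have $ge^Ze^Y=ge^Y\exp(\operatorname{Ad}(e^{-Y})Z)$, and the last factor is bounded and fixes ξ. By (a) and (3.2), $f_n(ge^Ze^Y)\approx\xi$ uniformly in g, Y and Z. Let v be the correction given by (b), and take $V=\operatorname{Ad}(e^Y)\log v$. ∎

Put
$$\zeta=\xi-\max(0,\langle\tau,\xi\rangle)\,\tau.$$
Then $\langle\tau,\zeta\rangle\le0$, and α(ζ) ≤ α(ξ) < 0 for all α ∈ I.

**Lemma 4.3.** *If β ∈ J and β(ζ) ≥ 0, then $\mathcal S_n\exp\mathfrak g_\beta=\mathcal S_n$ for large n.*

*Proof.* Let Y = ζ − λτ with λ > 0 small. Then $Y\in\mathfrak h_n$ for large n. Also there are $0<c_1<c_2$ with $\beta(Y)\ge-c_1$ and $\alpha(Y)\le-c_2$ for all α ∈ I.

Let $Z\in\mathfrak g_\beta$ with |Z| ≤ 1, and let m be a positive integer. Apply Lemma 4.2(c) to Z/m and tY, where $t=(\log m)/c_1$. For each $g\in\mathcal S_n$ we obtain V with $|V|\le m^{-c_2/c_1}$ and $ge^{Z/m}e^V\in\mathcal S_n$. After m repetitions,
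$$g\,e^{Z/m}e^{V_1}\cdots e^{Z/m}e^{V_m}\in\mathcal S_n,\qquad\sum_i|V_i|\le m^{1-c_2/c_1}.$$
As m → ∞ with n fixed, this product converges to $ge^Z$. Since $\mathcal S_n$ is closed, $ge^Z\in\mathcal S_n$. ∎

If $\langle\tau,\xi\rangle\le0$, then ζ = ξ, and Lemma 4.3 already shows that $\mathcal S_n$ is $N_J$-invariant.

### 4.2. The case $\langle\tau,\xi\rangle>0$

In this case the direction ξ points into the horoball, and ζ is the projection of ξ to $\tau^\perp$.

**Lemma 4.4.** *For large n, if $g,gv\in\mathcal S_n$ with $v\in N_I$, then v = 1.*

*Proof.* Let $\zeta_n$ be the projection of ξ to $\tau_n^\perp$. For large n, every α ∈ I is negative on $\zeta_n$. If v ≠ 1, there is therefore t ∈ ℝ such that $v'=e^{-t\zeta_n}ve^{t\zeta_n}$ has |v′| = 1.

Since $\mathbb R\zeta_n\subset\mathfrak h_n$, both $ge^{t\zeta_n}$ and $ge^{t\zeta_n}v'$ lie in $\mathcal S_n\exp\mathfrak h_n$. If this happened for infinitely many n, Lemma 4.2(a) and (3.2) would give, in the limit, a nontrivial element of $N_I$ fixing ξ. This is impossible. ∎

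**Lemma 4.5.** *Let $\Pi\subset\mathfrak a$ be a two-dimensional subspace containing τ. Let $N_\Pi$ be the subgroup of N corresponding to the positive roots in Π. For large n, if $g,gm\in\mathcal S_n$ with $m\in N_\Pi$, then $m\in N_J$.*

*Proof.* Suppose that along a subsequence there are such elements with $m\notin N_J$. We suppress their dependence on n. We will find a point of $\Omega_n$ at which $\sigma_n$ is close to two well separated flags.

*Step 1: a factorisation of m.* Some root of I lies in Π, so the orthogonal projection $\zeta_\Pi$ of ζ to Π is nonzero. Measure arguments of vectors in Π so that arg τ = 0 and $\arg\zeta_\Pi=\pi/2$. The projection of ξ to Π then has argument θ ∈ (0, π/2). Positive roots in Π have arguments in [−π/2, π/2]. Such a root lies in I exactly when its argument is less than θ − π/2.

Among the roots that occur in log m, let α have the least argument, and write arg α = −ψ. Then α ∈ I and 0 < ψ ≤ π/2.

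For an interval E of angles containing no two that differ by π, let $U_E$ be the unipotent group corresponding to the roots in Π with argument in E. If E is the disjoint union of intervals E₁ and E₂, then $U_E=U_{E_1}U_{E_2}$. Put
$$U=U_{(-\psi,\pi-\psi)},\qquad U'=U_{(0,\pi-\psi]}.$$

Since −α is not positive, m = um′ with $1\ne u\in U_{\{-\psi\}}$ and m′ ∈ U. The Bruhat decomposition of the rank one subgroup attached to α gives
$$u=u_1su_2,\qquad u_1,u_2\in U_{\{\pi-\psi\}},$$
where s normalises A and induces the reflection $s_\alpha$. The element u₂ normalises U, so we can write
$$u_2m'u_2^{-1}=y_1y_2,\qquad y_1\in U_{(-\psi,0)},\quad y_2\in U_{[0,\pi-\psi)}.$$

The reflection $s_\alpha$ acts on arguments by $t\mapsto\pi-2\psi-t$. It sends (−ψ, 0) to (π − 2ψ, π − ψ), which lies in (0, π − ψ) because ψ ≤ π/2. Hence $h=u_1sy_1s^{-1}$ lies in U′. Finally write $(y_2u_2)^{-1}=zh'$ with $z\in U_{\{0\}}$ and h′ ∈ U′. Since $m=u_1sy_1y_2u_2$, we obtain
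$$mzh'=hs.\tag{4.2}$$

Any root of argument 0 lies in J and vanishes on ζ. Lemma 4.3 therefore gives $gmz\in\mathcal S_n$.

*Step 2: reaching the wall ker α.* All roots of U′ are positive on ζ. Fix λ > 0 so small that they are also positive on $Y_1=\zeta-\lambda\tau$. Both α(Y₁) and α(ξ) are negative, so there is c > 0 such that $Y_*=Y_1-c\xi$ lies in ker α.

We claim that for any $g_n\in\mathcal S_n$, $h_n\in U'$ and $a_n\in A$, if $T_n$ grows fast enough, then
$$f_n(g_nh_na_ne^{T_nY_*})\text{ is defined and}\approx\xi.\tag{4.3}$$

Indeed, if $T_n$ grows fast enough, then $e^{-T_nY_1}a_n^{-1}h_na_ne^{T_nY_1}\to1$ and $b_{\tau_n}(a_ne^{T_nY_1}o)\to\infty$. Lemma 4.2(a) and (3.2) give $f_n(g_nh_na_ne^{T_nY_1})\approx\xi$. Consider the geodesic
$$x_n(t)=g_nh_na_ne^{T_nY_1-t\xi}o.$$
For 0 ≤ t ≤ 1 it is within o(1) of $g_na_ne^{T_nY_1-t\xi}o$. Along the latter geodesic, $b_{\tau_n}$ is large and increases at rate $\langle\tau_n,\xi\rangle$, which has a positive limit. By convexity of $b_{\tau_n}$, we have $x_n(t)\in\Omega_n$ for all t ≥ 0. Lemma 3.1, applied to the ξ-attractor ξ in $\mathcal F$ up to time $cT_n$, proves (4.3).

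*Step 3: the contradiction.* Choose a ∈ A with k = sa ∈ K. By (4.2), and because $s_\alpha Y_*=Y_*$,
$$(gmz)\,h'a\,e^{T_nY_*}=g\,h\,e^{T_nY_*}\,k.$$
Apply (4.3) to the left side and to $ghe^{T_nY_*}$. Since $f_n(\,\cdot\,k)=k^{-1}f_n(\,\cdot\,)$, we get $\xi=s_\alpha\xi$. This contradicts α(ξ) < 0. ∎

*Proof of Proposition 4.1.* We first finish the proof of $N_J$-invariance. It remains to treat the case $\langle\tau,\xi\rangle>0$, and there only the roots β ∈ J not proportional to τ, since the others are covered by Lemma 4.3. Let Π be the span of β and τ.

Let $g\in\mathcal S_n$ and $Z\in\mathfrak g_\beta$ with |Z| ≤ 1. By Lemmas 4.2(c) and 4.4, there is a unique $V\in\mathfrak n_I$ with $ge^Ze^V\in\mathcal S_n$.

For each α ∈ I outside Π, linear independence lets us fix Y with
$$\langle\tau,Y\rangle<0,\qquad\beta(Y)=0,\qquad\alpha(Y)<0.$$
For large n, Lemma 4.2(c) applies to tY for every t ≥ 0. By uniqueness, $|\operatorname{Ad}(e^{-tY})V|\le1$ for all t ≥ 0. So V has no component in $\mathfrak g_\alpha$.

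It follows that $e^Ze^V\in N_\Pi$. Lemma 4.5 gives $e^Ze^V\in N_J$, so V = 0 and $ge^Z\in\mathcal S_n$. Thus in all cases $\mathcal S_nN_J=\mathcal S_n$ for large n.

Now choose $g_n\in\mathcal S_n$ and put $\xi_n=g_n\xi$. The elements $p\in B_n$ with $p\xi=\xi_n$ form the set $g_nN_J\exp\mathfrak h_n$. So (4.1) follows from Lemma 4.2(a). ∎

## 5. Proof of Theorem 2.2

This is where we use higher rank.

### 5.1. Maximal parabolic subgroups

Suppose Q is maximal. Let α₀ be the unique simple root with $\alpha_0(\xi_+)>0$. We show that the points $\xi_n$ of Proposition 4.1 satisfy (3.1). If $\xi=\xi_+$, this is exactly (4.1). So assume $\xi\ne\xi_+$.

We must show that $d_{x_n}(\sigma_n(x_n),\xi_n)\to0$ for any points $x_n=p_no$ with $p_n\in B_n$. Replace $\sigma_n$ by the restriction of $p_n^{-1}\sigma_n$ to $\Omega_n$, and $\xi_n$ by $p_n^{-1}\xi_n$. This preserves (4.1), because $B_n$ is a semigroup. So we may assume $x_n=o$.

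Let w be the shortest element of W with $w\xi_+=\xi$. It keeps every simple root other than α₀ positive. As w ≠ 1, we have wα₀ < 0. Write $\xi_n=u_n\dot w\xi_+$ with $u_n\in N$, and choose $k_n\in K$ with $u_n\dot w\in k_nAN$. Then $\xi_n=k_n\xi_+$. Passing to a subsequence, assume
$$k_n\to k,\qquad\sigma_n(o)\to k\eta.$$
Our task is to prove that $\eta=\xi_+$.

*Step 1: a direction.* Choose $Y_0\in\mathfrak a$ on which α₀ vanishes and all other simple roots are negative. **Since the rank is at least two, $Y_0\ne0$.** Admissibility gives $\langle\tau,Y_0\rangle<0$. Put
$$Y_1=-\lambda w^{-1}H,\qquad Y=Y_0+Y_1,$$
with λ > 0. Then $\alpha_0(Y)=\alpha_0(Y_1)>0$. Take λ so small that $|Y_1|<-\langle\tau,Y_0\rangle$ and $Y_1-Y_0$ lies in the interior of $\mathfrak a^+$. Let ℓ be the segment from 2Y₁ to Y. It has direction $Y_0-Y_1$ and does not contain 0.

*Step 2: generic flats.* Call v ∈ W, and also the chamber $-v\mathfrak a^+$, *good* if for every n the set
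$$\{u\in N:k_nu\dot v\in\mathcal O\}$$
is nonempty. These sets are Zariski open, so they are then dense in N.

The group $\dot wN\dot w^{-1}$ fixes ξ, and it is the product of its intersections with N and N⁻. Hence for every u ∈ N we can write
$$k_nu=q_n\bar u_n\dot w,\qquad q_n\in NA,\quad q_n\xi=\xi_n,\quad\bar u_n\in N^-.\tag{5.1}$$
In particular the chamber $-w^{-1}\mathfrak a^+$, which contains 2Y₁ in its interior, is good.

Suppose a wall ker α of a good chamber $-v\mathfrak a^+$ is given by a positive root α that is positive on the interior of this chamber. In G/P⁻, the point $\dot vP^-$ lies in the closure of $N\dot s_\alpha\dot vP^-$, as one sees in the rank one subgroup attached to α. Since $\mathcal O$ is open and right P⁻-invariant, $s_\alpha v$ is good.

Every positive root decreases along ℓ. Approximating ℓ by segments that cross one wall at a time, we see that ℓ is covered by good closed chambers.

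Now fix u ∈ N such that $ku\in\mathcal O$, and such that $k_nu\dot v\in\mathcal O$ for all n and all good v. The first condition is also open and dense, because NP⁻/P⁻ is open and dense in G/P⁻. By Baire's theorem, such u are dense in N.

*Step 3: the field far along the ray in direction Y.* Let $T_n$ grow sufficiently fast. By Lemma 2.1(a) and the admissibility of $\tau_n$, the segment $k_nu\exp(T_n\ell)o$ lies in $\Omega_n$. Writing $t_n=2\lambda T_n$, equation (5.1) gives
$$k_nue^{2T_nY_1}=q_ne^{-t_nH}\,\big(e^{t_nH}\bar u_ne^{-t_nH}\big)\,\dot w.$$
Here $q_ne^{-t_nH}\in B_n$ sends ξ to $\xi_n$, and the factor in parentheses tends to 1. By (4.1) and (3.2),
$$f_n(k_nue^{2T_nY_1})\approx w^{-1}\xi=\xi_+.$$
The point $\xi_+$ is a $(Y_1-Y_0)$-attractor. Lemma 3.1, applied along the segment, yields
$$f_n(k_nue^{T_nY})\approx\xi_+.\tag{5.2}$$

*Step 4: returning along the ray.* For large n the elements $k_nu$ lie in a compact subset of $\mathcal O$. By Lemma 2.1(a),
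$$b_{\tau_n}(k_nue^{tY}o)\ge t\big(-\langle\tau_n,Y_0\rangle-|Y_1|\big)-C\qquad(t\ge0),$$
with C independent of n. So there is t₀ such that $k_nue^{tY}o\in\Omega_n$ for all t ≥ t₀ and all large n.

Let $\mathfrak u$ be the nilradical of Lie Q. Embed $\mathcal F$ equivariantly in the projective space of $\bigwedge^{\dim\mathfrak u}\mathfrak g$ by sending $\xi_+$ to the line $\bigwedge^{\dim\mathfrak u}\mathfrak u$. The weight ω of this line satisfies $\langle\omega,\alpha_0\rangle>0$.

Let $\mathcal A\subset\mathcal F$ consist of the lines lying in the sum of the weight spaces with weights μ such that μ(Y) ≥ ω(Y). This set contains $\xi_+$. It is a Y-attractor in $\mathcal F$, since under $e^{-jY}$ every line outside it converges into the sum of the remaining weight spaces. Also $(s_{\alpha_0}\omega)(Y)<\omega(Y)$, because α₀(Y) > 0. Thus
$$s_{\alpha_0}\xi_+\notin\mathcal A.\tag{5.3}$$

Starting from (5.2), apply Lemma 3.1 backwards along the ray, from time $T_n$ to time t₀. It shows that $d(f_n(k_nue^{t_0Y}),\mathcal A)\to0$. By (3.2), these points converge to $e^{-t_0Y}u^{-1}\eta$. Hence $u^{-1}\eta\in\mathcal A$.

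This holds for a dense set of u, and $\mathcal A$ does not depend on u. So $\overline{N\eta}\subset\mathcal A$. Every element of W that moves $\xi_+$ has $s_{\alpha_0}$ in its reduced words. Therefore the closure of every Schubert cell other than $\{\xi_+\}$ contains $s_{\alpha_0}\xi_+$. By (5.3), $\eta=\xi_+$. This proves (3.1) for maximal Q.

### 5.2. General parabolic subgroups

Write $Q=\bigcap Q_i$ with each $Q_i$ maximal, and embed $\mathcal F$ in $\prod G/Q_i$. By §5.1, along a subsequence the i-th component of $\sigma_n$ satisfies (3.1) for some $\xi_n^i\in G/Q_i$. It suffices to show that the tuple $(\xi_n^i)_i$ lies in $\mathcal F$ for large n. The Tits building is a flag complex, so it is enough to show that its entries are pairwise incident.

For given i and j, choose $g_n$ so that $g_n^{-1}\xi_n^i$ and $g_n^{-1}\xi_n^j$ are A-fixed. By Lemma 2.1(b), we may arrange that $g_no\in\Omega_n$. This A-fixed pair is within o(1) of the corresponding components of $f_n(g_n)$, which are incident. Incidence is a closed condition and there are finitely many A-fixed pairs. So the pair is incident for large n. This completes the proof of Theorem 2.2. ∎

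## 6. The boundary of the thick part

Let G have rank at least 2, and let Γ be an irreducible nonuniform lattice. Put
$$D(x)=d(x,\Gamma o),\qquad X_R=\{D\le R\}.$$

By Margulis's arithmeticity theorem [Ma], $G=\mathbf G(\mathbb R)^\circ$ for a ℚ-simple adjoint group $\mathbf G$, and Γ is commensurable with $\mathbf G(\mathbb Z)$. No compact factors are needed, since Γ is nonuniform. We assume $\Gamma\subset\mathbf G(\mathbb Z)$; passing to finite index is harmless by §7.2.

Let $\mathfrak t$ be the Lie algebra of a maximal ℚ-split torus, with closed positive chamber $\mathfrak t^+$. Choose the Iwasawa decomposition so that $\mathfrak t^+\subset\mathfrak a^+$. Let Θ be the compact set of unit vectors in $\mathfrak t^+$.

Every τ ∈ Θ is admissible. Indeed, $\mathbf G$ is the restriction of scalars of an absolutely simple group, and its ℚ-split torus is embedded diagonally in the simple factors of G.

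We use the following consequence of the theory of Siegel sets [Bo]: *there is a finite set $F\subset\mathbf G(\mathbb Q)\cap G$ such that every point of X is within a uniformly bounded distance of $\Gamma F\exp(\mathfrak t^+)o$.*

The lower bound in the next proof is the one familiar from work on Siegel's conjecture; compare [Le].

**Lemma 6.1.** *There is C₀ with the following property. If $D(x_n)\to\infty$, then along a subsequence there are $g_n\in G$, $t_n\in\mathbb R$ and τ ∈ Θ such that $g_n^{-1}x_n$ is bounded and the functions $D_n(x)=D(g_nx)-t_n$ converge locally uniformly to a function $D_\infty$ with*
$$|D_\infty+b_\tau|\le C_0.$$

*Proof.* For τ ∈ Θ, let $U_\tau$ be the group corresponding to the roots positive on τ. It is the unipotent radical of a rational parabolic subgroup.

Suppose first that τ spans an edge of $\mathfrak t^+$. Let v be a rational vector spanning the top exterior power of Lie $U_\tau$. Its weight is a rational character of the Levi subgroup. The ℚ-split centre of that subgroup has Lie algebra ℝτ, so the weight is cτ with c > 0. For a K-invariant norm, it follows that
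$$\log\|g^{-1}v\|=c\,b_\tau(go)+\log\|v\|.$$
For q ∈ F, the vectors $\gamma^{-1}qv$, γ ∈ Γ, are nonzero and have bounded denominators. Hence $b_\tau$ is bounded below on $q^{-1}\Gamma o$.

Since $b_\tau$ is linear in τ, there is C₀ such that $b_\tau\ge-C_0$ on $q^{-1}\Gamma o$ for all τ ∈ Θ and q ∈ F. Enlarge C₀ so that $d(qo,o)\le C_0$ for q ∈ F. Then
$$-b_\tau(x)-C_0\le D(qx)\le d(x,o)+C_0\qquad(x\in X,\ \tau\in\Theta,\ q\in F).\tag{6.1}$$

Along a subsequence, $x_n$ is at bounded distance from $g_no$, where $g_n=\gamma_nqe^{t_n\tau_n}$, $t_n\to\infty$, and $\tau_n\to\tau$ in Θ. By (6.1),
$$D_n\ge-b_{\tau_n}-C_0,\qquad D_n(e^{-t\tau_n}o)\le-t+C_0\quad(0\le t\le t_n).$$
The functions $D_n$ are 1-Lipschitz, so a subsequence converges. Its limit satisfies $D_\infty\ge-b_\tau-C_0$ and
$$D_\infty(x)\le\lim_{t\to\infty}\big(d(x,e^{-t\tau}o)-t\big)+C_0.$$
On the parallel set $\mathcal P$ of the line $e^{\mathbb R\tau}o$, the last limit equals $-b_\tau(x)$. So the desired upper bound holds on $\mathcal P$.

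Finally, $D_n$ is invariant under $e^{-t_n\tau_n}(q^{-1}\Gamma q\cap U_\tau)e^{t_n\tau_n}$. The group in parentheses is cocompact in $U_\tau$, and $\alpha(t_n\tau_n)\to\infty$ for every root α of $U_\tau$. So these conjugates become dense in $U_\tau$, and $D_\infty$ is $U_\tau$-invariant. The function $b_\tau$ is also $U_\tau$-invariant, and $X=U_\tau\mathcal P$. Hence the upper bound holds everywhere. ∎

**Lemma 6.2.** *There is C with the following property. Let $R_n\to\infty$ and $x_n\in X_{R_n+1}$. Along a subsequence there are $g_n\in G$ with $g_n^{-1}x_n$ bounded, and a set Ω equal to X or to some $\Omega_\tau$ with τ ∈ Θ, such that:*

1. *each compact subset of Ω lies in $g_n^{-1}X_{R_n}$ for large n;*
2. *for each compact E ⊂ X, we have $E\cap g_n^{-1}X_{R_n-C}\subset\Omega$ for large n;*
3. *each flat contains a point that lies in $g_n^{-1}X_{R_n-C}$ for large n.*

*Proof.* If $R_n-D(x_n)\to\infty$ along a subsequence, take Ω = X and $g_no=x_n$. Otherwise apply Lemma 6.1; then $t_n-R_n$ is bounded. Pass to a subsequence and multiply $g_n$ on the right by a suitable fixed $e^{t\tau}$. We may then assume that $D(g_n\,\cdot\,)-R_n$ converges to a function lying between $-b_\tau-2C_0-1$ and $-b_\tau-1$. Take $\Omega=\Omega_\tau$ and C = 2C₀ + 2. Items 1 and 2 follow from these bounds, and item 3 from Lemma 2.1(b). ∎

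The next statement is essentially known [TW].

**Lemma 6.3.** *For some R₁, the set $X_{R_1}$ is connected and meets every flat.*

*Proof.* Connectedness for large R₁ follows from finite generation of Γ. Suppose there are flats $F_n$ with $\inf_{F_n}D\to\infty$. Choose $x_n\in F_n$ where D is within 1 of this infimum, and apply Lemma 6.1. A subsequence of $g_n^{-1}F_n$ converges to a flat on which $D_\infty$ is bounded below. This contradicts Lemma 2.1(b). ∎

By (2.1) and Lemma 6.3, the action of Γ on $\mathcal F$ is expansive.

## 7. Shadowing and stability

### 7.1. Extending fields into the cusps

We keep the hypotheses of §6, and fix 0 < δ < δ₀/4.

**Lemma 7.1.** *For every sufficiently small ε > 0 there is R₀ ≥ R₁ with the following property. If R ≥ R₀ and σ is an ε-field on $X_R$, then there is an ε-field σ′ on $X_{R+1}$ such that $d_x(\sigma(x),\sigma'(x))\le\delta$ for all $x\in X_{R_1}$.*

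The point is that ε does not increase.

*Proof.* Put δ′ = δ/(3κ). By Theorem 2.2 and Corollary 2.3, we can take ε ≤ δ′ so small that all ε-fields on X, and on $\Omega_\tau$ for τ ∈ Θ, are δ′-shadowed.

For $x\in X_{R+1}$, let m(x) be the largest integer m ∈ [0,R] such that σ is δ-shadowed on $B(x,m)\cap X_{R-C}$. Balls are open, so m = 0 always qualifies. Let σ′(x) be a point that δ-shadows σ on $B(x,m(x))\cap X_{R-C}$.

*Claim: m(x) → ∞ as R → ∞, uniformly in σ and x.*

Otherwise there are $R_n\to\infty$, fields $\sigma_n$ and points $x_n$ with $m(x_n)$ bounded. Take $g_n$ and Ω from Lemma 6.2. By item 1, the pointwise limit of the fields $g_n^{-1}\sigma_n$ along a nonprincipal ultrafilter is an ε-field on Ω. It is δ′-shadowed by some ξ.

Let E be any closed ball, and choose a finite 1-net in E ∩ Ω. For infinitely many n, the point ξ is a 2δ′-shadow of $g_n^{-1}\sigma_n$ on the net. Since κ(2δ′ + ε) ≤ δ, it is then a δ-shadow on E ∩ Ω. By item 2, this set contains $E\cap g_n^{-1}X_{R_n-C}$. As E is arbitrary, $m(x_n)$ is unbounded. This proves the claim.

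For large R we now have m(x) ≥ 1 and R − C ≥ R₁. This gives the required estimate on $X_{R_1}$.

It remains to show that σ′ is an ε-field for large R. If not, there are $R_n\to\infty$, fields $\sigma_n$ and points $x_n,y_n\in X_{R_n+1}$ with
$$d(x_n,y_n)\le1,\qquad d_{x_n}(\sigma_n'(x_n),\sigma_n'(y_n))>\varepsilon.$$
Take $g_n$ from Lemma 6.2. Along a subsequence, the points $g_n^{-1}\cdot\sigma'_n(x_n)$ and $g_n^{-1}\cdot\sigma'_n(y_n)$ converge to distinct points ξ and η. By (2.1) and item 3, there is z ∈ X with $d_z(\xi,\eta)\ge\delta_0$ and $g_nz\in X_{R_n-C}$ for large n. By the claim, both $\sigma'_n(x_n)$ and $\sigma'_n(y_n)$ eventually δ-shadow $\sigma_n$ at $g_nz$. Hence $d_z(\xi,\eta)\le2\delta$, a contradiction. ∎

For fields defined on $X_{R_1}$, write $\Delta(\sigma,\sigma')=\sup_{x\in X_{R_1}}d_x(\sigma(x),\sigma'(x))$.

**Lemma 7.2.** *For sufficiently small ε, any two ε-fields on $X_{R_1}$ with Δ(σ,σ′) ≤ 2δ satisfy Δ(σ,σ′) ≤ δ.*

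*Proof.* Otherwise take counterexamples $\sigma_n,\sigma_n'$ with $\varepsilon_n\to0$, and points $x_n$ at which they are more than δ apart. After translating by Γ and passing to a subsequence, $x_n$ converges, $\sigma_n(x_n)\to\xi$ and $\sigma_n'(x_n)\to\eta\ne\xi$.

Since $X_{R_1}$ is connected and $\varepsilon_n\to0$, the fields converge pointwise to the constants ξ and η. Thus $d_x(\xi,\eta)\le2\delta$ on all of $X_{R_1}$. This contradicts (2.1) and Lemma 6.3. ∎

**Proposition 7.3.** *The action of Γ on $\mathcal F$ has the shadowing property.*

*Proof.* Choose ε so that Lemmas 7.1 and 7.2 and Corollary 2.3 apply, and take R₀ from Lemma 7.1. Every ε′-pseudo-orbit satisfies
$$d(\gamma'z_\gamma,z_{\gamma'\gamma})\le C(\gamma')\,\varepsilon',\tag{7.1}$$
with a constant depending only on γ′.

For $x\in X_{R_0}$ choose $\gamma_x\in\Gamma$ with $d(x,\gamma_xo)\le R_0$, and put $\sigma_0(x)=\gamma_xz_{\gamma_x^{-1}}$. For d(x,y) ≤ 1, the elements $\gamma_x^{-1}\gamma_y$ range over a finite set. So if ε′ is small enough, (7.1) shows that σ₀ is an ε-field and that
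$$d(\gamma^{-1}\sigma_0(\gamma o),z_{\gamma^{-1}})\le\delta\quad\text{for all }\gamma\in\Gamma.$$

Lemma 7.1 gives ε-fields $\sigma_j$ on $X_{R_0+j}$ with $\Delta(\sigma_j,\sigma_{j+1})\le\delta$. By induction and Lemma 7.2, $\Delta(\sigma_0,\sigma_j)\le\delta$ for every j. A pointwise ultralimit of the $\sigma_j$ is an ε-field $\sigma_\infty$ on all of X, with $\Delta(\sigma_0,\sigma_\infty)\le\delta$. By Corollary 2.3, some point δ-shadows $\sigma_\infty$. This point 3δ-shadows the pseudo-orbit. ∎

### 7.2. Theorem B when there is no rank one cusp

For a uniform lattice in any rank, $X_R=X$ for large R. Expansiveness then follows from (2.1). Shadowing follows by applying Corollary 2.3 directly to the field σ₀ above.

By (7.1), shadowing is independent of the generating set. The same inequality shows that it passes from a finite index subgroup to the whole group, and from Ad Γ to Γ. Expansiveness plainly passes in the same way.

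It therefore suffices to treat $\prod\Gamma_j$ acting on $\prod\mathcal F_j$, where each factor action is expansive and has the shadowing property. The product action is expansive. Consider the j-th coordinate of a sufficiently fine pseudo-orbit. For each $\gamma'\in\prod_{i\ne j}\Gamma_i$, the family $(z^j_{\gamma\gamma'})_{\gamma\in\Gamma_j}$ is shadowed by a point ξ(γ′). Multiplying γ′ by a generator changes this family by a uniformly small amount, because the factors commute. By expansiveness, ξ(γ′) is independent of γ′. This proves shadowing for the product.

Stability now follows by Walters's argument [Wa, CL]. Let δ be small compared with the expansiveness constant. If ρ is close to ρ₀, then for each $z\in\mathcal F$ the family $(\rho(\gamma)z)_\gamma$ is a fine pseudo-orbit. So it is δ-shadowed by a unique point φ(z).

Then d(φ(z), z) ≤ δ, and uniqueness gives equivariance. If $z_k\to z$, every limit point of $\phi(z_k)$ δ-shadows the ρ-orbit of z, so φ is continuous. For small δ, φ is homotopic to the identity of the closed manifold $\mathcal F$, so it is surjective.

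This proves Theorem A, and all of Theorem B except the "only if" assertion, which is proved in §9. ∎

## 8. Proof of Theorem C

**Lemma 8.1.** *If there is no rank one cusp, every nonzero tangent vector to $\mathcal F$ has unbounded Γ-orbit.*

*Proof.* By projecting the vector and passing to finite index, we may assume that Q is maximal and that Γ is either uniform or as in §6. Write $|v|_{go}=|g^{-1}v|$. Let v ≠ 0 be tangent at $k\xi_+$, with k ∈ K. The function $x\mapsto|v|_x$ is unbounded along $ke^{tH}o$, which settles the uniform case.

In the other case, we first show that this function is unbounded on $\Omega_\tau$ for every admissible τ. Suppose it is bounded. As in §5.1, choose Y with α₀(Y) > 0 and $|Y-Y_0|<-\langle\tau,Y_0\rangle$. For the dense set of u ∈ N with $ku\in\mathcal O$, the ray $kue^{tY}o$ eventually lies in $\Omega_\tau$. So $e^{-tY}u^{-1}k^{-1}v$ stays bounded in $\mathfrak g/\mathfrak q$ as t → ∞. Hence $u^{-1}k^{-1}v$ has no component in $\mathfrak g_{-\alpha_0}$.

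This says that $k^{-1}v$ is Killing-orthogonal to $\operatorname{Ad}(N)\mathfrak g_{\alpha_0}$. The simple root spaces generate Lie N, so $\operatorname{Ad}(N)\mathfrak g_{\alpha_0}$ spans the nilradical $\mathfrak u=\mathfrak q^\perp$. Thus v = 0, a contradiction.

Next, there is R such that for all $x\in X_R$ and all v ≠ 0, some $y\in X_R$ has $|v|_y\ge2|v|_x$. Otherwise, apply Lemma 6.2 to a sequence of counterexamples with R → ∞, normalised by $|v|_x=1$. The limit is a nonzero vector whose norm is bounded on X or on some $\Omega_\tau$, which we have excluded.

Iterating, $|v|_x$ is unbounded on $X_R$, and hence on Γo. ∎

By Lemma 8.1 and compactness of the unit tangent bundle, there are a finite set E ⊂ Γ and r > 0 such that
$$\max_{\gamma\in E}d(\gamma z,\gamma z')\ge2L\,d(z,z')\quad\text{whenever }d(z,z')\le r.$$
Choose $\mathcal U$ so that the semi-conjugacy φ is within r/2 of the identity, and let ρ be as in Theorem C.

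If φ(z) = φ(z′), then $m=\sup_\gamma d(\rho(\gamma)z,\rho(\gamma)z')$ is at most r. By the displayed inequality and the Lipschitz hypothesis, for any pair at distance at most r, some ρ(γ) with γ ∈ E at least doubles that distance. So m ≥ 2m, and z = z′. Hence φ is a homeomorphism. ∎

## 9. Rank one cusps

*Proof of "only if" in Theorem B.* If there is a rank one cusp, then Γ projects onto a nonuniform lattice in a rank one factor $G_j$. Pseudo-orbits of that lattice pull back to Γ, using true orbits in the other coordinates. So we may assume that G has rank one.

Let τ be the unit vector in $\mathfrak a^+$, and let $\xi_-$ be the second A-fixed point. After conjugation, Γ ∩ N is a lattice in N and $b_\tau$ is bounded below on Γo [GR]. Write $\gamma=n_\gamma e^{Y_\gamma}k_\gamma$ in NAK. Then $\langle\tau,Y_\gamma\rangle$ is bounded above. Consequently the elements $n_\gamma^{-1}n_{\gamma s}$, for s ∈ S, lie in a fixed compact set.

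Choose a large compact neighbourhood E of 1 in N, and then u ∈ Γ ∩ N far from E. Define
$$z_{\gamma^{-1}}=\begin{cases}\gamma^{-1}\xi_-&\text{if }n_\gamma\in E,\\ \gamma^{-1}u\xi_-&\text{otherwise.}\end{cases}$$

An error occurs only when exactly one of $n_\gamma$ and $n_{\gamma s}$ lies in E. In that case both $n_\gamma^{-1}$ and $n_\gamma^{-1}u$ are far from 1. Since $\langle\tau,Y_\gamma\rangle$ is bounded above, both $\gamma^{-1}\xi_-$ and $\gamma^{-1}u\xi_-$ are then close to $k_\gamma^{-1}\xi_+$. So we obtain ε-pseudo-orbits with ε arbitrarily small.

However, $z_1=z_{u^{-1}}=\xi_-$. A (δ₀/2)-shadowing point ξ would have both ξ and $u^{-1}\xi$ in $\bar B(\xi_-,\delta_0/2)$. This is impossible for large u, because N acts properly on $\mathcal F\setminus\{\xi_+\}$. ∎

*Proof of Proposition D.* Cut the torus cusp at depths tending to infinity. On the k-th boundary torus choose a primitive closed geodesic of length $l_k>2\pi$, representing $\gamma_k\in\Gamma$. Glue in $D^2\times T^{n-2}$ so that this curve bounds a disc.

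The Gromov–Thurston construction (see [Sc]) extends the hyperbolic metric to a complete nonpositively curved metric on the resulting manifold $M_k$. Locally on the filling it has the form
$$dr^2+f_1(r)^2d\theta^2+f_2(r)^2|dy|^2,\qquad r_0\le r\le0,$$
with f₁ and f₂ convex and nondecreasing. Near r = 0 they equal $l_ke^r/2\pi$ and $e^r$. Near r = r₀ they equal r − r₀ and a positive constant.

The group Γ acts on the Hadamard manifold $\widetilde M_k$ through $\pi_1M_k$, and $\gamma_k$ acts trivially. The exponential maps at the base points identify balls of radius $R_k\to\infty$ in $\mathbb H^n$ and $\widetilde M_k$ isometrically. This identification respects each fixed γ ∈ Γ on the ball of radius $R_k-d(o,\gamma o)$. Identify both visual boundaries with the unit tangent sphere at o. We obtain actions $\rho_k$ of Γ on $S^{n-1}$.

In any Hadamard manifold, consider a ray starting at γo. By CAT(0) comparison, the direction from o to its endpoint differs by O(d(o,γo)/R) from the direction to its point at time R. For fixed R and large k, the latter direction is the same in $\widetilde M_k$ as in $\mathbb H^n$. Hence $\rho_k(\gamma)\to\rho_0(\gamma)$ uniformly.

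But $\rho_k(\gamma_k)$ is the identity and $\rho_0(\gamma_k)$ is not. So no surjection semi-conjugates $\rho_k$ to ρ₀. ∎

For the remaining nonuniform rank one lattices, we have shown that shadowing fails, but we make no claim about topological stability.

## References

[BM] J. Bowden, K. Mann, *C⁰ stability of boundary actions and inequivalent Anosov flows*, arXiv:1909.02324.

[Bo] A. Borel, *Introduction aux groupes arithmétiques*, Hermann, 1969.

[BRW] A. Brown, F. Rodriguez Hertz, Z. Wang, *Boundary actions by higher-rank lattices: classification and embedding in low dimensions, local rigidity, smooth factors*, arXiv:2405.16202.

[CINS] C. Connell, M. Islam, T. Nguyen, R. Spatzier, *Boundary actions of lattices and C⁰ local semi-rigidity*, arXiv:2303.00543.

[CL] N.-P. Chung, K. Lee, *Topological stability and pseudo-orbit tracing property of group actions*, Proc. Amer. Math. Soc. 146 (2018).

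[GR] H. Garland, M. S. Raghunathan, *Fundamental domains for lattices in (ℝ-)rank 1 semisimple Lie groups*, Ann. of Math. 92 (1970).

[Ka] M. Kanai, *A new approach to the rigidity of discrete group actions*, Geom. Funct. Anal. 6 (1996).

[Ki] S. Kim, *Local C⁰-semi-rigidity of meandering-hyperbolic actions*, arXiv:2607.22216.

[KKL] M. Kapovich, S. Kim, J. Lee, *Structural stability of meandering-hyperbolic group actions*, J. Inst. Math. Jussieu 23 (2024).

[KS] A. Katok, R. Spatzier, *Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions*, Proc. Steklov Inst. Math. 216 (1997).

[Le] E. Leuzinger, *Tits geometry, arithmetic groups and the proof of a conjecture of Siegel*, arXiv:math/0211340.

[Ma] G. A. Margulis, *Discrete subgroups of semisimple Lie groups*, Springer, 1991.

[MM] K. Mann, J. F. Manning, *Stability for hyperbolic groups acting on boundary spheres*, arXiv:2104.01269.

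[MMW1] K. Mann, J. F. Manning, T. Weisman, *Stability of hyperbolic groups acting on their boundaries*, arXiv:2206.14914.

[MMW2] K. Mann, J. F. Manning, T. Weisman, *Topological stability of relatively hyperbolic groups acting on their boundaries*, arXiv:2402.06144.

[NW] T. Nguyen, T. Weisman, *Stability for boundary actions of cocompact lattices in Euclidean buildings*, arXiv:2607.14668.

[OT] A. Osipov, S. Tikhomirov, *Shadowing for actions of some finitely generated groups*, Dyn. Syst. 29 (2014).

[Sc] V. Schroeder, *A cusp closing theorem*, Proc. Amer. Math. Soc. 106 (1989).

[Su] D. Sullivan, *Quasiconformal homeomorphisms and dynamics II*, Acta Math. 155 (1985).

[TW] G. Tomanov, B. Weiss, *Closed orbits for actions of maximal tori on homogeneous spaces*, Duke Math. J. 119 (2003).

[Wa] P. Walters, *On the pseudo orbit tracing property and its relationship to stability*, Lecture Notes in Math. 668, Springer, 1978.
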